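# Smoothed Estimating Equations for Almost Every Parameter: The Exact Rate in Binary Quantile Regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the binary response model with a conditional quantile restriction, smoothing the indicator function is known to beat the cube-root rate when the choice probability and the regressor density are smooth in the regressors. We show that such smoothness is needed only at a null set of parameter values. Suppose there are $d\ge2$ continuous regressors and the error distribution is smooth in its own argument, while the heteroskedasticity and the regressor density are merely bounded and measurable. For almost every coefficient vector, the smoothed maximum score estimator is asymptotically normal, with zero mean, at the rate $n^{-(d+1)/(2d+4)}$. This rate improves toward $n^{-1/2}$ as regressors are added. No estimator does better, even in a heteroskedastic probit model with known design. We also find the optimal rate for every integer degree of smoothness, and we give consequences for panel data and instrumental variables quantile regression.

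## 1. Introduction

Quantile restrictions lead to estimators that involve an indicator function of a linear index. Replacing the indicator by a smooth function lowers variance and introduces bias. Kaplan and Sun (2017) analyze this tradeoff for instrumental variables quantile regression (IV-QR), where their smoothed estimating equations (SEE) give a second-order gain. They regard smoothness of the underlying density as indispensable for any gain. They close by proposing the strategy for other nonsmooth models, in particular for choosing the bandwidth of the smoothed maximum score estimator.

In that model, smoothing changes the rate of convergence, but it appears to come at a price. The attraction of Manski's (1975, 1985) model is that heteroskedasticity is unrestricted, and then the best uniform rate is $n^{-1/3}$. The faster rates of Horowitz (1992) require the heteroskedasticity and the design to be smooth. We show that the price need not be paid, outside a null set of coefficients.

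There are three main findings. First, with no smoothness in the regressors, the bias of the SEE at bandwidth $h$ is $o(h^{(d+1)/2})$ for almost every coefficient vector. Here $d$ is the number of continuous regressors. Second, Horowitz's estimator with $h\propto n^{-1/(d+2)}$ is then asymptotically normal at the rate
$$n^{-(d+1)/(2d+4)},$$
and the usual standard errors are valid. The exponent is $3/8$ for two continuous regressors, $2/5$ for three, and $4/9$ for seven. Third, this rate is exact, with no logarithmic gap. Each additional continuous regressor is worth precisely half a derivative, until the smoothness of the error distribution becomes the binding constraint.

The literature on rates in this model is large. Chamberlain (1986) shows that the information is zero, and Kim and Pollard (1990) derive the cube-root limit of Manski's estimator. Horowitz (1992, 1993) obtains the rate $n^{-k/(2k+1)}$ under smoothness of order $k$ and proves it minimax. Kordas (2006) treats quantiles other than the median. Blevins and Khan (2013), Chen and Zhang (2015), Jun, Pinkse, and Wan (2017), and Chen, Gao, and Wen (2025) accelerate convergence with other estimators, again by assuming smoothness in the regressors. Liu et al. (2026) obtain root-$n$ rates from surrogate criteria under further restrictions. Where dimension affects these rates, as in Gao, Xu, and Xu (2020), it slows them down. We know of no earlier result for this model in which it speeds them up.

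The analytic fact behind our upper bound is classical. The Radon transform gains $(d-1)/2$ derivatives in $L^2$, so most projections of a rough function are smooth. See Natterer (1986), Peres and Schlag (2000), and the survey by Mattila (2004). Lemma 1 is a version of this fact. Our contribution is its consequence for estimation and the matching statistical lower bound.

Section 2 introduces the model. Section 3 bounds the bias and variance of the SEE, Section 4 studies the estimator, and Section 5 shows optimality. Section 6 turns to panel data and IV-QR. Proofs are in the appendix.

## 2. Smoothed Estimating Equations

### 2.1. Setup

We observe $n$ iid copies of $(Y,X)$, where
$$Y=1\{X'\beta+U\ge0\},\qquad P(U<0\mid X)=q\in(0,1).$$
Write $X=(T',D')'$. The vector $T\in\mathbb R^d$ contains continuous regressors, with $d\ge2$. The vector $D$ contains a constant and any other regressors, discrete or not.

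The coefficient on $T_1$ is normalized to one. Writing also $X=(T_1,W')'$ and $\beta=(1,\theta')'$, the index is
$$v(X,\theta)=T_1+W'\theta,\qquad\theta\in\Theta,$$
where $\Theta\subset\mathbb R^p$ is a closed cube. We write $v$ for the index at the true parameter.

Let $\tilde Y=Y-(1-q)$, and let $G$ be the integral of a kernel $K$. The estimator $\hat\theta$ is any measurable maximizer over $\Theta$ of
$$S_n(b)=\frac1n\sum_{i=1}^n\tilde Y_i\,G\!\left(\frac{v(X_i,b)}h\right).$$
An interior maximizer solves the SEE $m_n(\hat\theta)=0$, where
$$m_n(b)=\frac1{nh}\sum_{i=1}^nW_i\tilde Y_i\,K\!\left(\frac{v(X_i,b)}h\right).$$
With $H_n(b)=-\partial m_n(b)/\partial b'$, the usual variance estimator is $\hat\Sigma=\hat Q^{-1}\hat\Omega\hat Q^{-1}$, where
$$\hat Q=H_n(\hat\theta),\qquad\hat\Omega=\frac1{nh}\sum_{i=1}^nW_iW_i'\tilde Y_i^2K^2\!\left(\frac{v(X_i,\hat\theta)}h\right).$$

The law of $(X,U)$ is the nuisance parameter, and it varies freely of $\theta$. We hold it fixed and ask what happens for almost every $\theta$.

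Only some coefficients need to be generic. Let $\mathcal S$ denote either $\Theta$ or a *slice* of $\Theta$, obtained by fixing the coefficients on the nonconstant components of $D$ at arbitrary interior values. A slice carries $d$-dimensional Lebesgue measure. Results on slices cover, for example, the hypothesis that a treatment dummy has coefficient exactly zero.

### 2.2. Comparison with the worst case

Let $z_q=\Phi^{-1}(q)$ and consider the heteroskedastic probit model
$$P(U<u\mid X=x)=\Phi(z_q+a(x)u),\qquad P(Y=1\mid X)=\Phi(a(X)v-z_q).\tag{1}$$
Compare $(\theta,\,a\equiv1)$ with a parameter $\theta^*$ at distance $\tau$. Pair $\theta^*$ with $a(x)=v(x,\theta)/v(x,\theta^*)$ where $|v(x,\theta)|$ exceeds a large multiple of $\tau$, and with $a(x)=1$ elsewhere.

Under Assumption 1 below, the two choice probabilities differ by $O(\tau)$ on an event of probability $O(\tau)$ and agree off it. The samples therefore have Kullback–Leibler divergence $O(n\tau^3)$. At no $\theta$ can the rate $n^{-1/3}$ be improved locally uniformly over measurable $a$.

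This construction aligns the heteroskedasticity with the hyperplane $\{v=0\}$. Our results show that one function $a$ cannot be aligned with many hyperplanes at once.

## 3. Bias and Variance of the SEE

Let $F(u\mid x)=P(U<u\mid X=x)$, with derivatives taken in $u$. Fix integers $r\ge2$ and $s\ge0$, which measure smoothness in the error and in the regressors, respectively. The leading case is $s=0$. Define
$$\kappa=\min\left\{r,\ s+\frac{d+1}2\right\},\qquad\delta_n=n^{-\kappa/(2\kappa+1)}.$$

**Assumption 1.** For some constant $L$:

(i) $|X|\le L$, and $T$ has a conditional density $\pi(\cdot\mid D)\le L$.

(ii) $T_1$ has a conditional density $f(\cdot\mid W)\le L$.

(iii) There is a set $\mathcal A$ with $E[WW'1\{W\in\mathcal A\}]\ge I/L$ such that $f(y-w'\theta\mid w)\ge1/L$ for all $w\in\mathcal A$, $\theta\in\Theta$, and $|y|\le1/L$.

For a function $g$ of $X$, define, using weak derivatives,
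$$N_s(g)^2=\sum_{k=0}^sE\int_{\mathbb R^d}\left|\partial_{t_1}^k\{g(t,D)\pi(t\mid D)\}\right|^2dt.$$
Every bounded measurable $g$ satisfies $N_0(g)^2\le L\|g\|_\infty^2$.

**Assumption 2.** $F$ belongs to the class $\mathcal F$ of jointly measurable conditional distribution functions with the following properties, for a given constant $M$.

(i) For every $x$, $F(0\mid x)=q$. On $[-1/M,1/M]$, the function $F(\cdot\mid x)$ has $r$ derivatives bounded by $M$, and $F'(\cdot\mid x)\ge1/M$.

(ii) If $s\ge1$, then $N_s(F^{(j)}(0\mid\cdot))\le M$ for $1\le j<r$.

**Assumption 3.** $K$ is supported on $[-1,1]$ and has a Lipschitz derivative on $\mathbb R$. Also $\int K=1$, and $\int u^jK(u)\,du=0$ for $1\le j<m$, for some integer $m>\kappa$. Finally, $G(y)=\int_{-\infty}^yK$.

Assumption 1 is a standard identification condition with all continuity requirements removed. Assumption 2(i) restricts each error distribution separately, as does the density condition of Kaplan and Sun (2017). For large $M$, it holds in (1) for every measurable $a$ bounded away from zero and infinity. Assumption 2(ii) is empty when $s=0$. In that case, the fourth-order kernel used by Kaplan and Sun satisfies Assumption 3 for $d\le6$.

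Below, $C$ denotes constants that do not depend on $n$, $h$, $\theta$, or $F\in\mathcal F$.

The bias of the SEE is built from weighted averages over thin slabs:
$$B_h^\psi g(\theta)=E\left[g(X)\,\frac1h\psi\!\left(\frac{v(X,\theta)}h\right)\right].$$
For a rough $g$ and a particular $\theta$, vanishing moments of $\psi$ need not make this small. For almost every $\theta$, they do.

**Lemma 1.** *Suppose $T$ has a conditional density given $D$. Let $\psi$ be bounded and compactly supported, with $u\psi(u)$ Lipschitz and $\int u^j\psi(u)\,du=0$ for $0\le j<k$. Let $0<\gamma<k$ and $\gamma\le s+(d-1)/2$. If $g$ is bounded and $N_s(g)<\infty$, then*
$$\int_{\mathcal S}\sup_{h>0}h^{-2\gamma}|B_h^\psi g(\theta)|^2\,d\theta\le C\left\{\|g\|_\infty^2+N_s(g)^2\right\},$$
*where $C$ does not depend on $g$. Moreover, $B_h^\psi g(\theta)=o(h^\gamma)$ as $h\to0$ for almost every $\theta\in\mathcal S$.*

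Let $\mu_h(\theta)=E_{\theta,F}\,m_n(\theta)$ and $\Omega_h(\theta)=nh\operatorname{Var}_{\theta,F}m_n(\theta)$.

**Theorem 2.** *Let Assumptions 1–3 hold. Then*
$$\sup_{F\in\mathcal F}\int_{\mathcal S}\ \sup_{0<h\le1/M}h^{-2\kappa}|\mu_h(\theta)|^2\,d\theta<\infty,$$
*and $I/C\le\Omega_h(\theta)\le CI$ for all small $h$. If $r>s+(d+1)/2$, then each $F\in\mathcal F$ has $\mu_h(\theta)=o(h^\kappa)$ for almost every $\theta\in\mathcal S$.*

Balancing $h^{2\kappa}$ against $1/(nh)$ gives $h\propto n^{-1/(2\kappa+1)}$. When $s=0$ and $r\ge(d+1)/2$, this is $h\propto n^{-1/(d+2)}$. The exponent is found by counting continuous regressors.

## 4. Distribution of the Parameter Estimator

Let $X_\theta=(-W'\theta,W')'$ and define
$$Q(\theta)=E\left[WW'F'(0\mid X_\theta)f(-W'\theta\mid W)\right],$$
$$\Omega(\theta)=q(1-q)\left(\int K^2\right)E\left[WW'f(-W'\theta\mid W)\right].$$
Both matrices are positive definite.

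**Theorem 3.** *Let Assumptions 1–3 hold with $r>s+(d+1)/2$, and let $h=cn^{-1/(2\kappa+1)}$ for any $c>0$. For every $F\in\mathcal F$ and almost every $\theta\in\mathcal S$,*
$$\sqrt{nh}\,(\hat\theta-\theta)\overset d\to N(0,\Sigma),\qquad\hat\Sigma\overset p\to\Sigma=Q(\theta)^{-1}\Omega(\theta)Q(\theta)^{-1}.$$
*In particular, when $s=0$ the rate of convergence is $n^{-(d+1)/(2d+4)}$.*

The exceptional set depends on the law of $(X,U)$. One might worry that, at each $n$, some $F$ makes the approximation poor over much of the parameter space. The next result rules this out, for every $r\ge2$.

**Theorem 4.** *Let Assumptions 1–3 hold.*

*(i) If $h=cn^{-1/(2\kappa+1)}$, then*
$$\lim_{B\to\infty}\limsup_{n\to\infty}\ \sup_{F\in\mathcal F}\int_{\mathcal S}P_{\theta,F}\left(|\hat\theta-\theta|>B\delta_n\right)d\theta=0.$$

*(ii) If $nh^3\to\infty$ and $nh^{2\kappa+1}\to0$, then the interval $\mathrm{CI}_j=\hat\theta_j\pm z_{1-\alpha/2}\{\hat\Sigma_{jj}/(nh)\}^{1/2}$ satisfies*
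$$\sup_{F\in\mathcal F}\int_{\mathcal S}\left|P_{\theta,F}(\theta_j\in\mathrm{CI}_j)-(1-\alpha)\right|d\theta\to0.$$

## 5. Optimality of the Rate

Discarding a null set removes the obstruction in Section 2.2, so it is natural to ask whether a different estimator could gain more. It cannot. The following bound applies to each coefficient separately, and to estimators that know the distribution of $X$.

**Theorem 5.** *Let Assumption 1 hold, let $D$ have finite support, and suppose $N_s(1)<\infty$, which is automatic for $s=0$. Let $M$ be sufficiently large. Take any estimators $\tilde\theta_n$, any coordinate $j$, and any positive sequence $\varepsilon_n\to0$.*

*(i) As $n\to\infty$,*
$$\inf_{F\in\mathcal F}\int_\Theta P_{\theta,F}\left(|\tilde\theta_{nj}-\theta_j|\le\varepsilon_n\delta_n\right)d\theta\to0.$$

*(ii) If $r\ge s+(d+1)/2$, there is a single $F\in\mathcal F$ of the probit form (1), depending on neither $n$ nor $\theta$, such that*
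$$\liminf_{n\to\infty}P_{\theta,F}\left(|\tilde\theta_{nj}-\theta_j|\le\varepsilon_n\delta_n\right)=0\quad\text{for almost every }\theta\in\Theta.$$

Theorems 4(i) and 5(i) identify $\delta_n$ as the exact rate when performance is averaged over $\theta$ and the worst case is then taken over $F$. Theorems 3 and 5(ii) identify it as the exact rate for fixed $F$ and almost every $\theta$. For comparison, Horowitz's rate with $s$ derivatives of the regressor density corresponds to $\kappa=s+1$.

The idea of the lower bound is simplest when $s=0$. Let the scale $a$ vary independently over about $h^{-d}$ small regions. Far from the hyperplane $\{v=0\}$, a change in $\theta$ can be imitated by a small change in each region's scale. Close to the hyperplane, there are few observations. These two sources carry information of orders $h^{-d-1}$ and $nh$, which balance at $h=n^{-1/(d+2)}$.

## 6. Other Estimating Equations

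### 6.1. Panel data with fixed effects

Following Manski (1987), let $Y^t=1\{(X^t)'\beta+U^t\ge0\}$ for $t=0,1$. The errors include the fixed effect and have a common conditional distribution function $F(\cdot\mid X^0,X^1)$. Set $X=X^1-X^0$ and $\tilde Y=Y^1-Y^0$. The constant in $X$ represents a time effect.

**Corollary 6.** *Let $s=0$ and $r>(d+1)/2$, let Assumptions 1 and 3 hold, and let $X^0$ be bounded. Suppose that, uniformly in the regressors, $F$ has $r+p$ bounded derivatives on $\mathbb R$ and $F'$ is bounded away from zero on compact sets. If $h=cn^{-1/(d+2)}$, then for almost every $\theta\in\mathcal S$, $\sqrt{nh}(\hat\theta-\theta)$ has a centered normal limit whose variance is consistently estimated by $\hat\Sigma$.*

### 6.2. IV-QR

Now let $Y$ be continuous, and consider the just-identified model
$$E\zeta=0,\qquad\zeta=Z\left(1\{Y<X'\beta_0\}-q\right).$$
Here $X,Z\in\mathbb R^p$ are bounded, $X$ contains a constant, and $E(ZZ')$ is nonsingular.

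Changing $\beta_0$ while fixing the error law does not change the smoothing bias in this model. We instead move along the least favorable family $dP_\lambda=(1+\lambda'\zeta)\,dP$, for $\lambda$ near zero. If the population moment has a nonsingular Jacobian at $\beta_0$, Brouwer's theorem gives a nearby solution of the moment condition under each such $P_\lambda$.

**Proposition 7.** *Suppose $Y$ has a bounded conditional density given $(X,Z)$. Suppose also that $Y$ and $d-1\ge1$ of the regressors have a bounded joint conditional density given the other regressors. Let $K$ satisfy Assumption 3 with $m>(d+1)/2$.*

*There is a cube centered at $\beta_0$ such that, for almost every small $\lambda$, every $\beta$ in the cube that solves the moment condition under $P_\lambda$ satisfies*
$$E_\lambda\left[Z\left\{G\!\left(\frac{X'\beta-Y}h\right)-q\right\}\right]=o(h^{(d+1)/2}).$$
*Let $\bar m_n$ be $n^{-1/2}$ times the sample sum of these smoothed moments, and let $V$ be the variance of the unsmoothed moment under $P_\lambda$. For $h=cn^{-1/d}$,*
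$$E_\lambda(\bar m_n'V^{-1}\bar m_n)=p-h\left(1-\int_{-1}^1G^2\right)\operatorname{tr}(V^{-1}\Gamma)+o(h),$$
*where $\Gamma=\lim_{h\to0}(2h)^{-1}E_\lambda[ZZ'1\{|Y-X'\beta|\le h\}]$.*

The left side is the mean squared error criterion of Kaplan and Sun (2017), which equals $p$ without smoothing. Suppose $\Gamma\ne0$ and, as they assume, $\int_{-1}^1G^2<1$. Smoothing then gives a strict gain for almost every $\lambda$, although no density has been assumed continuous.

## 7. Conclusion

With several continuous regressors, rough heteroskedasticity and rough designs impose the cube-root rate only on a null set of coefficients. Elsewhere, the ordinary smoothed estimator attains a faster rate that is determined by the number of regressors and cannot be improved.

Section 2.2 shows that the exceptional set cannot be eliminated by a uniform statement. We have not optimized the bandwidth constant $c$. Nonlinear indices, and designs concentrated on curved sets, are left open.

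## Appendix of Proofs

Let $e$ be the unit vector for the intercept. Assumption 1(ii) gives
$$P(|v(X,b)|\le y)\le2Ly\qquad\text{for all }b\in\mathbb R^p,\ y>0.\tag{A.1}$$

Write $\Lambda=E(\tilde Y\mid X)=q-F(-v\mid X)$. It has the sign of $v$ and satisfies $|\Lambda|\le M|v|$. For $|v|\le1/M$,
$$|\Lambda|\ge\frac{|v|}M,\qquad\Lambda=\sum_{j=1}^{r-1}a_j(X)v^j+O(|v|^r),\qquad a_j(x)=\frac{(-1)^{j+1}}{j!}F^{(j)}(0\mid x).\tag{A.2}$$

We use one standard maximal inequality. For a class of functions $g$ with envelope $\bar g$,
$$E\sup_g\left|\frac1n\sum_{i=1}^ng(Y_i,X_i)-Eg\right|\le C\left(\frac{E\bar g^2}n\right)^{1/2}.\tag{A.3}$$
This holds for VC-subgraph classes of bounded index. It also holds for classes indexed by a bounded subset of $\mathbb R^p$ with $|g_z-g_{z^*}|\le|z-z^*|\bar g$. See van der Vaart and Wellner (1996, Theorems 2.6.7, 2.7.11, 2.14.1, and 2.14.2).

### Proof of Lemma 1

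*A square function bound.* Split $\theta=(\theta_T,\theta_D)$, with $\theta_T\in\mathbb R^{d-1}$. Condition on $D$, and set $\varphi(t)=g(t,D)\pi(t\mid D)$ and
$$R_h(\theta_T,y)=\int\varphi(t)\,\frac1h\psi\!\left(\frac{t_1+\theta_T't_{-1}+y}h\right)dt.$$
The Fourier transform of $R_h$ in $y$ is $\hat\psi(h\tau)\hat\varphi(-\tau,-\tau\theta_T)$.

The vanishing moments give $|\hat\psi(u)|\le C\min(|u|^k,1)$. Hence $c_\psi=\int_0^\infty u^{-2\gamma-1}|\hat\psi(u)|^2du$ is finite. By Plancherel's theorem,
$$\int_0^\infty\!\!\int_{\mathbb R}h^{-2\gamma}|R_h(\theta_T,y)|^2\,dy\,\frac{dh}h=\frac{c_\psi}{2\pi}\int_{\mathbb R}|\tau|^{2\gamma}|\hat\varphi(\tau,\tau\theta_T)|^2\,d\tau.$$

Integrate over the bounded range of $\theta_T$. The region $|\tau|\le1$ contributes at most $C\|\varphi\|_1^2\le C\|g\|_\infty^2$. On $|\tau|>1$ we have $|\tau|^{2\gamma}\le|\tau|^{2s}|\tau|^{d-1}$. The substitution $\xi=(\tau,\tau\theta_T)$ has Jacobian $|\tau|^{d-1}$, so this region contributes at most
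$$C\int|\xi_1|^{2s}|\hat\varphi(\xi)|^2\,d\xi\le C\|\partial_{t_1}^s\varphi\|_2^2.$$

Now $B_h^\psi g(\theta)=E\,R_h(\theta_T,D'\theta_D)$, and changing the intercept translates $D'\theta_D$. Jensen's inequality, followed by integration over the intercept first, gives
$$\int_{\mathcal S}\int_0^\infty h^{-2\gamma}|B_h^\psi g(\theta)|^2\,\frac{dh}h\,d\theta\le C\left\{\|g\|_\infty^2+N_s(g)^2\right\}.\tag{A.4}$$
This step did not use the Lipschitz condition.

*The supremum over $h$.* Let $\chi(u)=u\psi(u)$. Its derivative is bounded and compactly supported, and $\int u^j\chi'=-j\int u^j\psi=0$ for $0\le j<k$. Thus (A.4) also holds with $\chi'$ in place of $\psi$.

Almost surely $v\ne0$, and then $h^{-1}\psi(v/h)=v^{-1}\chi(v/h)$. By Fubini's theorem, $B_h^\psi g$ is locally absolutely continuous in $h$, with $h\,\partial_hB_h^\psi g=-B_h^{\chi'}g$.

Regard $y=h^{-\gamma}B_h^\psi g(\theta)$ as a function of $\log h$. Its derivative is $y'=-\gamma y-h^{-\gamma}B_h^{\chi'}g(\theta)$. By (A.4), both $y$ and $y'$ belong to $L^2(\mathbb R)$ for almost every $\theta$. Such a function vanishes at $\pm\infty$ and satisfies $\sup y^2\le\int(y^2+y'^2)$. Both claims follow. ∎

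### Proof of Theorem 2

Let $\psi_j(u)=u^jK(u)$. By (A.1) and (A.2),
$$\mu_h(\theta)=\sum_{j=1}^{r-1}h^jB_h^{\psi_j}(Wa_j)(\theta)+O(h^r).$$
Since $W$ does not involve $T_1$, each component of $Wa_j$ has $N_s$ at most $LN_s(a_j)\le C$. For $j<m$, the moments of $\psi_j$ of orders $0,\dots,m-j-1$ vanish. We treat the terms as follows.

- If $j<\kappa$, apply Lemma 1 with $k=m-j$ and $\gamma=\kappa-j$. This is allowed because $\kappa<m$ and $\kappa-1\le s+(d-1)/2$.
- If $j=\kappa$, apply Lemma 1 with $k=1$ and $\gamma=1/2$.
- If $j>\kappa$, use $|B_h^{\psi_j}(Wa_j)|\le C$, which follows from (A.1).

Each term satisfies the stated integral bound and is $o(h^\kappa)$ almost everywhere. The remainder is $O(h^\kappa)$, and it is $o(h^\kappa)$ when $r>\kappa$.

For the variance, $\mu_h=O(h)$ uniformly, so
$$\Omega_h=E\left[WW'\tilde Y^2h^{-1}K^2(v/h)\right]+O(h^3).$$
The two bounds follow from Assumption 1(ii–iii) and $\min(q,1-q)\le|\tilde Y|\le1$. ∎

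### A stochastic expansion

Define
$$J_h(\theta,z)=-E\left[a_1WW'\,\frac v{h^2}K'\!\left(\frac vh+W'z\right)\right],\qquad Q_h(\theta)=E\left[a_1WW'\,\frac1h\left(1-\frac{|v|}h\right)_+\right].$$
Assumptions 1 and 2 give $I/C\le Q_h\le CI$ for small $h$.

**Lemma 8.** *Let Assumptions 1–3 hold. There is a constant $\rho$ such that $\Delta_h(\theta)=\sup_{|z|\le\rho}\|J_h(\theta,z)-Q_h(\theta)\|$ has the following properties.*

*(i) As $h\to0$, $\Delta_h\to0$ almost everywhere on $\mathcal S$ for each $F$, and $\sup_F\int_{\mathcal S}\Delta_h\,d\theta\to0$.*

*(ii) Let $h\to0$ and $nh^3\to\infty$. Consider any sequence $(\theta,F)=(\theta_n,F_n)$ in $\Theta\times\mathcal F$ with $\theta_n$ bounded away from $\partial\Theta$ and $\Delta_h(\theta_n)\to0$. Then*
$$\hat\theta-\theta=\{Q_h^{-1}+o_p(1)\}\,m_n(\theta),\qquad\hat Q=Q_h+o_p(1).$$
*If also $\mu_h=o(h)$, then $\hat\Omega=\Omega_h+o_p(1)$.*

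*Proof.* The first step follows the rate argument of Kim and Pollard (1990).

*Localization.* Let $S_n^0(b)=n^{-1}\sum_i\tilde Y_i1\{v(X_i,b)\ge0\}$. Let $S^0$ and $S$ be the expectations of $S_n^0$ and $S_n$. Then
$$S_n(b)=\int K(u)S_n^0(b-hue)\,du.\tag{A.5}$$

The difference $S^0(\theta)-S^0(b)$ is the expectation of $|\Lambda|$ over the event that the two indicators differ. They differ whenever $v$ lies strictly between $0$ and $-W'(b-\theta)$. By Assumption 1(iii) and (A.2), for $b\in\Theta$,
$$S^0(\theta)-S^0(b)\ge\frac1{2LM}E\left[1\{W\in\mathcal A\}\min\left(|W'(b-\theta)|,\tfrac1L,\tfrac1M\right)^2\right]\ge\frac{|b-\theta|^2}C.$$

Smoothing changes the indicator at $b$ only when $|v(X,b)|\le h$. On that event, $|\Lambda|\le M(h+L|b-\theta|)$. Hence $|S(b)-S^0(b)|\le Ch(h+|b-\theta|)$. We can therefore fix $\rho\ge1$ so that
$$S(\theta)-S(b)\ge|b-\theta|^2/C\qquad\text{for }b\in\Theta,\ |b-\theta|\ge\rho h.$$

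The functions $\tilde Y(1\{v(X,b)\ge0\}-1\{v\ge0\})$ with $|b-\theta|\le y$ form a VC-subgraph class with envelope $1\{|v|\le Ly\}$. By (A.1), (A.3), and (A.5), for $y\ge h$,
$$E\sup_{|b-\theta|\le y}|(S_n-S)(b)-(S_n-S)(\theta)|\le C(y/n)^{1/2}.$$
Markov's inequality on the shells $2^k\rho h<|b-\theta|\le2^{k+1}\rho h$ now gives
$$P(|\hat\theta-\theta|>\rho h)\le C\sum_{k\ge0}\frac{(2^kh/n)^{1/2}}{(2^kh)^2}\le\frac C{\sqrt{nh^3}}.\tag{A.6}$$

*Part (ii).* The entries of $\tilde YWW'K'(v/h+W'z)$, for $|z|\le\rho$, form Lipschitz classes with envelope $C1\{|v|\le Ch\}$. By (A.3),
$$\sup_{|z|\le\rho}\|H_n(\theta+hz)-EH_n(\theta+hz)\|=O_p\big((nh^3)^{-1/2}\big).$$
By (A.1) and (A.2), $EH_n(\theta+hz)=J_h(\theta,z)+O(h)$ uniformly. Thus $H_n=Q_h+o_p(1)$ uniformly on the ball of radius $\rho h$ around $\theta$.

By (A.6), with probability tending to one $\hat\theta$ lies in this ball and is interior to $\Theta$. In that case $m_n(\hat\theta)=0$, so
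$$m_n(\theta)=\left[\int_0^1H_n\big(\theta+u(\hat\theta-\theta)\big)\,du\right](\hat\theta-\theta).$$
This proves the first two claims.

If $\mu_h=o(h)$, it follows that $\hat\theta-\theta=o_p(h)$. Replacing $\hat\theta$ by $\theta$ then changes $\hat\Omega$ by at most
$$C\,\frac{|\hat\theta-\theta|}h\cdot\frac1{nh}\sum_i1\{|v(X_i,\theta)|\le Ch\}=o_p(1).$$
The resulting average has mean $\Omega_h+o(1)$ and variance $O(1/(nh))$.

*Part (i).* For $|y|\le L\rho$, let
$$\psi_y(u)=-uK'(u+y)-(1-|u|)_+.$$
These functions have a common compact support and are Lipschitz in $(u,y)$. Integration by parts shows that $\int\psi_y=0$. Moreover,
$$J_h(\theta,z)-Q_h(\theta)=E\left[a_1WW'h^{-1}\psi_{W'z}(v/h)\right].$$

Fix $\epsilon>0$. Round $z$ to a finite $\epsilon$-net, and then round $W'z$ to a finite $\epsilon$-grid. By (A.1), the error is at most $C\epsilon$. Each entry of the rounded expression is a finite sum of terms $B_h^{\psi_y}g$ with $\|g\|_\infty\le C$.

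Lemma 1, with $s=0$, $k=1$, and $\gamma=1/2$, gives
$$\Delta_h(\theta)\le C\epsilon+h^{1/2}\Gamma_\epsilon(\theta),$$
where $\int_{\mathcal S}\Gamma_\epsilon^2\,d\theta$ is bounded uniformly in $F$ for each $\epsilon$. Let $h\to0$, and then let $\epsilon\to0$ along a sequence. ∎

### Proof of Theorem 3

Since $\kappa\ge3/2$, we have $nh^3\to\infty$. Conditioning on $W$ and using $E(\tilde Y^2\mid X)=q(1-q)+(2q-1)\Lambda$ gives
$$Q_h(\theta)=\int(1-|u|)_+\,Q(\theta-hue)\,du,$$
$$\Omega_h(\theta)=\frac{\int K^2(u)\,\Omega(\theta-hue)\,du}{\int K^2}+O(h).$$
The Lebesgue differentiation theorem, applied in the intercept, shows that $Q_h\to Q$ and $\Omega_h\to\Omega$ almost everywhere on $\mathcal S$.

Take an interior $\theta$ at which these limits hold, $\Delta_h\to0$, and $\mu_h=o(h^\kappa)$. By Theorem 2 and Lemma 8(i), almost every $\theta$ qualifies. At such a point, $\sqrt{nh}\,\mu_h\to0$.

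The summands of $\sqrt{nh}\,m_n(\theta)$ are bounded by $C/\sqrt{nh}$. Lindeberg's theorem therefore gives $\sqrt{nh}\,m_n(\theta)\overset d\to N(0,\Omega)$. Lemma 8(ii) completes the proof. ∎

### Proof of Theorem 4

By Lemma 8(i), there is a sequence $\epsilon_n\to0$ such that $\{\theta\in\mathcal S:\Delta_h(\theta)>\epsilon_n\}$ has measure tending to zero, uniformly in $F$. For a large constant $A$, call $(\theta,F)$ *good* if
$$\operatorname{dist}(\theta,\partial\Theta)\ge1/A,\qquad|\mu_h(\theta)|\le Ah^\kappa,\qquad\Delta_h(\theta)\le\epsilon_n.$$
By Theorem 2, the other values of $\theta$ have measure at most $C/A+o(1)$, uniformly in $F$. All conclusions of Lemma 8(ii) hold along every sequence of good pairs.

For part (i), good pairs satisfy $E|m_n(\theta)|^2\le CA^2\delta_n^2$. Uniformly over them,
$$P(|\hat\theta-\theta|>B\delta_n)\le CA^2/B^2+o(1).$$
Let $n$, $B$, and $A$ tend to infinity in that order.

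For part (ii), $\sqrt{nh}\,\mu_h\to0$ along every sequence of good pairs. The eigenvalues of $Q_h$ and $\Omega_h$ are bounded away from zero and infinity. Lindeberg's theorem and Lemma 8(ii) show that the $t$ statistic converges to $N(0,1)$ along every such sequence. The coverage error thus tends to zero uniformly over good pairs. Let $A\to\infty$. ∎

### Proof of Theorem 5

Set $h=n^{-1/(2\kappa+1)}$, so that $\delta_n=h^\kappa=(nh)^{-1/2}=o(h)$. Let $\Theta^+$ be the unit neighborhood of $\Theta$, and let $e_j$ be the $j$th unit vector.

A probit outcome with index $g(X)$ is a function of an $N(g(X),1)$ variable. By data processing and Pinsker's inequality, samples with indices $g$ and $g^*$ have total variation distance satisfying
$$\mathrm{TV}^2\le nE\{g(X)-g^*(X)\}^2.\tag{A.7}$$
Steps 1–4 treat the case $\kappa=s+(d+1)/2$.

*Step 1: A prior that does not depend on $\theta$.* Take a smooth $\phi\ge0$ supported on $[-1,1]^d$ whose integer translates sum to one. For $I=(k,D_0)$, with $k\in\mathbb Z^d$ and $D_0$ in the support of $D$, let
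$$\phi_I(t,D)=\phi(t/h-k)1\{D=D_0\},\qquad x_I=(hk,D_0).$$
Keep only the $O(h^{-d})$ indices for which the support of $\phi_I$ meets that of $X$.

Fix $\eta\in(0,1]$ and a measurable function $\ell$ with $|\ell|\le1$. In model (1), take
$$\log a=\ell+\eta h^s\sum_I\omega_I\phi_I,\tag{A.8}$$
where the $\omega_I$ are independent with density $\cos^2(\pi\omega/2)$ on $[-1,1]$. Let $\bar P_\theta$ be the resulting mixture law of the sample.

*Step 2: Imitating a change in $\theta$.* We claim that, for large $n$ and $|\tau|\le\delta_n$,
$$\int_{\Theta^+}\mathrm{TV}(\bar P_\theta,\bar P_{\theta+\tau e_j})\,d\theta\le\frac{C|\tau|}{\eta\delta_n},\tag{A.9}$$
uniformly in $\ell$ and $\eta$.

Write $v(x)=v(x,\theta)$ and $v^*(x)=v(x)+\tau w_j$, and let
$$\nu(x)=\min\{1,\,h/|v(x)|\}.$$
For large $n$ we have $|\tau w_j|\le h/2$ at all points under consideration. Where $|v(x)|\ge h$, define $R(x)=\log\{v^*(x)/v(x)\}$. Set $R_I=R(x_I)$ if $|v(x_I)|\ge h$, and $R_I=0$ otherwise. Then
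$$|R_I|\le C|\tau|\nu(x_I)/h.\tag{A.10}$$

Define $\omega_I^*=\omega_I-R_I/(\eta h^s)$. The corresponding scale is $a^*=a\exp(-\sum_IR_I\phi_I)$. We show that on the support of $X$,
$$|a^*(x)v^*(x)-a(x)v(x)|\le C|\tau|\nu(x).\tag{A.11}$$
Choose $C_0$ so that $|v(x)-v(x_I)|\le C_0h$ whenever $\phi_I(x)>0$ and $\theta\in\Theta^+$. There are two cases.

- Suppose $|v(x)|\le(2C_0+2)h$. Then $\nu(x)\ge1/C$, $|v^*-v|\le C|\tau|$, and $|a^*-a|\le C|\tau|/h$. These give (A.11).
- Suppose $|v(x)|>(2C_0+2)h$. If $\phi_I(x)>0$, then $|v|\ge|v(x)|/2\ge h$ on the segment from $x$ to $x_I$. Since $v$ is bounded, the gradient of $R$ in $t$ is at most $C|\tau|/v(x)^2$ on that segment. Hence $|\sum_IR_I\phi_I(x)-R(x)|\le C|\tau|h/v(x)^2$. Now (A.11) follows from $a^*v^*=av\exp(R-\sum_IR_I\phi_I)$.

The square root of the prior density has a square-integrable derivative on $\mathbb R$. A shift by $u$ therefore has squared Hellinger distance at most $Cu^2$. Squared Hellinger distance is subadditive over products. By (A.10), the laws of $\omega$ and $\omega^*$ satisfy
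$$\mathrm{TV}^2\le\frac{C\tau^2}{\eta^2h^{2s+2}}\sum_I\nu(x_I)^2.$$

Compare both $\bar P_\theta$ and $\bar P_{\theta+\tau e_j}$ with the mixture generated by $(\theta+\tau e_j,\omega^*)$. The last display, (A.7), and (A.11) give
$$\mathrm{TV}(\bar P_\theta,\bar P_{\theta+\tau e_j})^2\le C\tau^2\left\{nE\nu(X)^2+\frac1{\eta^2h^{2s+2}}\sum_I\nu(x_I)^2\right\}.$$
For each fixed $x$, integration over the intercept gives $\int_{\Theta^+}\nu(x)^2d\theta\le Ch$. The integral of the right side is thus at most
$$C\tau^2\left(nh+\eta^{-2}h^{-2s-d-1}\right)\le\frac{C\tau^2}{\eta^2\delta_n^2}.$$
The Cauchy–Schwarz inequality proves (A.9).

*Step 3: No estimator concentrates.* Let $0<\varepsilon\le\eta/9$ and $\mathcal E(\theta)=\{|\tilde\theta_{nj}-\theta_j|\le\varepsilon\delta_n\}$. Put $N=\lceil(\eta/\varepsilon)^{1/2}\rceil$ and $\theta^l=\theta+3l\varepsilon\delta_ne_j$ for $0\le l<N$.

Each shift is at most $3(\eta\varepsilon)^{1/2}\delta_n\le\delta_n$, and the events $\mathcal E(\theta^l)$ are disjoint. Therefore
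$$\sum_l\bar P_{\theta^l}(\mathcal E(\theta^l))\le1+\sum_l\mathrm{TV}(\bar P_\theta,\bar P_{\theta^l}).$$
Integrate over $\Theta^+$ and divide by $N$. Each of the translates of $\Theta^+$ contains $\Theta$, so (A.9) gives
$$\int_\Theta\bar P_\theta(\mathcal E(\theta))\,d\theta\le C(\varepsilon/\eta)^{1/2}.\tag{A.12}$$

Take $\ell=0$, $\eta=1$, and $\varepsilon=\varepsilon_n$. Every scale in the support of the prior satisfies $|\log a|\le1$ and has uniformly bounded $t$-derivatives up to order $s$. In model (1), $F^{(k)}(0\mid x)$ is a constant times $a(x)^k$. Leibniz's rule and $N_s(1)<\infty$ thus show that $F\in\mathcal F$ for large $M$. An infimum is at most a prior average, so (A.12) proves part (i) in this case.

*Step 4: One scale function for all sample sizes.* Choose large sample sizes $n_1<n_2<\cdots$ with $\varepsilon_{n_k}\le8^{-k}/9$, and let $h_k$ be the associated bandwidths. With all coefficients independent, define
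$$\log a=\sum_{k\ge1}2^{-k}h_k^s\sum_I\omega_I^{(k)}\phi_I^{(k)}.$$
The series and its $t$-derivatives up to order $s$ converge uniformly. As before, $F\in\mathcal F$ for large $M$.

Conditional on all levels other than $k$, this prior has the form (A.8) with $\eta=2^{-k}$. By (A.12),
$$E_a\int_\Theta\sum_kP_{\theta,a}\left(|\tilde\theta_{n_kj}-\theta_j|\le\varepsilon_{n_k}\delta_{n_k}\right)d\theta\le C\sum_k2^{-k}<\infty.$$
Hence, for some realization of $a$, the sum is finite for almost every $\theta$. Its terms then tend to zero, which proves part (ii).

*Step 5: The case $\kappa=r$.* Here a perturbation of the kind used by Horowitz (1993) suffices, because it does not depend on $\theta$. Let $\chi$ be a smooth function with values in $[0,1]$ that vanishes near zero and equals one outside $[-1,1]$. For $|\tau|\le\delta_n=h^r$, define
$$F_\tau(u\mid x)=\Phi\big(z_q+u+\tau w_j\chi(u/h)\big).$$
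For large $n$ and $M$, this belongs to $\mathcal F$.

The probit indices under $(\theta,F_0)$ and $(\theta+\tau e_j,F_\tau)$ differ by at most $L|\tau|$. They agree unless $|v(X,\theta+\tau e_j)|\le h$. By (A.1) and (A.7), the total variation distance is at most $C|\tau|/\delta_n$ for every $\theta$.

Repeat Step 3 with $\eta=1$, pairing $\theta^l$ with $F_{3l\varepsilon\delta_n}$. The average over $l$ of the resulting integrals is at most $C\varepsilon^{1/2}$, and so is the smallest of them. This completes part (i). ∎

### Proof of Corollary 6

Here
$$E(\tilde Y\mid X^0,X^1)=F(-(X^0)'\beta\mid X^0,X^1)-F(-(X^0)'\beta-v\mid X^0,X^1).$$
This has all the properties of $\Lambda$ listed at (A.2). The only change is that the coefficients $a_j$ now depend on $(X^0,X^1)$ and on $\theta$, with bounded $\theta$-derivatives up to order $p$.

We extend Lemma 1, with $s=0$, to such weights $g(\cdot\,;\theta)$. Dependence on $(X^0,X^1)$ is removed by conditioning on $X$. For the dependence on $\theta$, Sobolev's inequality on the cube $\Theta$ gives
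$$|B_h^\psi[g(\cdot\,;\theta)](\theta)|^2\le C\sum_{|\alpha|\le p}\int_\Theta|B_h^\psi[\partial_b^\alpha g(\cdot\,;b)](\theta)|^2\,db.$$
Apply Lemma 1 for each $b$. Its maximal bound carries over by Fubini's theorem. Its almost-everywhere limit carries over by dominated convergence, with the maximal function as the dominating function. The bias bounds of Theorem 2 and all of Lemma 8 now follow as before.

Both $a_1$ and $E(\tilde Y^2\mid X^0,X^1)$ are uniformly Lipschitz in $\theta$, the latter because $F'$ is bounded. Freeze these weights at each point of a countable dense subset of $\Theta$, and apply Lebesgue differentiation in the intercept. This shows that $Q_h$ and $\Omega_h$ converge for almost every $\theta$. The limit of $Q_h$ is positive definite, and the rest of the proof of Theorem 3 is unchanged. ∎

### Proof of Proposition 7

Put $v=Y-X'b$ and $\psi(u)=G(-u)-1\{u<0\}$. Then $u\psi(u)$ is Lipschitz. Integration by parts gives
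$$\int u^j\psi(u)\,du=\frac1{j+1}\int u^{j+1}K(-u)\,du=0,\qquad0\le j<m-1.$$

Under $P_\lambda$, the smoothed and unsmoothed population moments differ by $E[(1+\lambda'\zeta)Z\psi(v/h)]$. Apply Lemma 1 with $T_1=Y$, $\theta=-b$, $s=0$, and $\gamma=(d-1)/2$. Use as weights the entries of $Z$ and $Z\zeta'$, conditioned on $(Y,X)$. The difference is then $o(h^{(d+1)/2})$ for all $b$ outside a null set $\mathcal N$ that does not depend on $\lambda$.

The measures $E[ZZ'1\{v\in\cdot\}]$ and $E[ZZ'\zeta_l1\{v\in\cdot\}]$ have bounded densities. By Lebesgue differentiation in the intercept, we may enlarge $\mathcal N$ so that zero is a Lebesgue point of all these densities when $b\notin\mathcal N$.

Next let
$$\mu(b)=E[Z(1\{Y<X'b\}-q)],\qquad A(b)=E[Z(1\{Y<X'b\}-q)\zeta'].$$
Both functions are Lipschitz, and $A(\beta_0)=E(\zeta\zeta')$ is nonsingular. On a small cube around $\beta_0$, the moment condition under $P_\lambda$ is equivalent to $\lambda=-A(b)^{-1}\mu(b)$. This map is Lipschitz from a subset of $\mathbb R^p$ to $\mathbb R^p$, so it sends $\mathcal N$ to a null set. For almost every $\lambda$, no solution in the cube lies in $\mathcal N$. This proves the first claim.

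The function $\{G(-u)-q\}^2-(1\{u<0\}-q)^2$ vanishes outside $[-1,1]$. Since $\int\psi=0$, its integral is $\int_{-1}^1G^2-1$. At a solution outside $\mathcal N$, the second moment matrix of the smoothed moment is therefore
$$V-h\left(1-\int_{-1}^1G^2\right)\Gamma+o(h).$$
Finally, the cross terms in $E_\lambda(\bar m_n'V^{-1}\bar m_n)$ contribute $o(nh^{d+1})$, which is $o(h)$ when $h=cn^{-1/d}$. ∎
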